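\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\PGL}{\mathrm{PGL}_2}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\Av}{\mathsf E}
\newcommand{\hgt}{\mathrm{ht}}

\begin{document}

\title{Joint equidistribution of Hecke points along algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an integer polynomial of degree at least two. We show that the pairs $\bigl(\frac{a+i}{q},\frac{P(a)+i}{q}\bigr)$, $a \bmod q$, equidistribute on the product of two modular surfaces for almost all $q$, and along every sequence of squarefree $q$ whose number of prime factors tends to infinity. If $q$ is squarefree and has a divisor of moderate size, we save a power of $q$. The same holds for algebraic curves modulo $q$, uniformly in their coefficients. The proof uses no invariance of the joint distribution.
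\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hecke points along a curve}
Let $X=\SL(\Z)\backslash\SL(\R)$ be the space of unimodular lattices in $\R^2$, with its invariant probability measure $\mu$. A point $y\in\PP(\Z/q)$, viewed as a line in $(\Z/q)^2$, determines the \emph{Hecke point}
$$\Lambda_q(y)=q^{-1/2}\{v\in\Z^2:\ v \bmod q\in y\}\in X .$$
For $y=[a:1]$ we write $\Lambda_q(a)$. This lattice lies above the point $(a+i)/q$ of the modular surface.

It is classical that the $\Lambda_q(y)$ equidistribute as $q\to\infty$. The problem studied here is whether $\Lambda_q(y)$ and $\Lambda_q(z)$ become \emph{independent} when $y$ and $z$ are tied by an algebraic equation. This can fail: if $yz=-1$, one lattice is a rotation of the other. Our first result shows that for polynomials of degree at least two it does not fail, provided that the modulus factors.

For $f:X\to\R$, let $\|f\|$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$, taken with respect to a fixed left-invariant Riemannian metric on $\SL(\R)$. Let $\omega(q)$ be the number of distinct prime factors of $q$.

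\begin{theorem}\label{thm:poly}
Let $P\in\Z[t]$ have degree at least $2$. For bounded Lipschitz functions $f_1,f_2$ on $X$ one has
\begin{equation}\label{eq:main}
\frac1q\sum_{a \bmod q}f_1(\Lambda_q(a))\,f_2(\Lambda_q(P(a)))\longrightarrow\mu(f_1)\mu(f_2)
\end{equation}
\begin{enumerate}
\item along every sequence of squarefree $q$ with $\omega(q)\to\infty$;
\item along a set of integers $q$ of density one.
\end{enumerate}
If $q$ is squarefree and has a divisor in $[q^\eta,q^{1/10}]$, where $\eta>0$, the two sides of \eqref{eq:main} differ by $O_{P,\eta}(q^{-\delta\eta}\|f_1\|\|f_2\|)$. Here $\delta>0$ depends only on $\deg P$.
\end{theorem}

We deduce this from a statement about general curves. Fix $d\geq2$. For a prime $\ell$, consider a geometrically integral curve $Z\subset\PP\times\PP$ over $\F_\ell$ whose two projections have degrees $d_1,d_2$ satisfying
$$1\leq d_1,d_2\leq d,\qquad (d_1,d_2)\neq(1,1).$$
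A set obtained by deleting at most $d$ points from such a $Z(\F_\ell)$ will be called a \emph{$d$-curve modulo $\ell$}.

\begin{theorem}\label{thm:curve}
There are $C,\delta>0$, depending only on $d$, with the following property. Let $q=Nq'$, where $N$ is squarefree, $(N,q')=1$ and $N\leq q^{1/10}$. Let
$$\cZ=\prod_{\ell\mid N}\cZ_\ell\times\cZ'\ \subset\ \PP(\Z/q)^2,$$
where each $\cZ_\ell$ is a $d$-curve modulo $\ell$, and $\cZ'\subset\PP(\Z/q')^2$ is any subset on which both projections are at most $D$-to-one. Then
$$\Bigl|\sum_{(y,z)\in\cZ}f_1(\Lambda_q(y))f_2(\Lambda_q(z))-|\cZ|\,\mu(f_1)\mu(f_2)\Bigr|
\leq C^{1+\omega(q)}D\,q\,N^{-\delta}\|f_1\|\|f_2\|.$$
\end{theorem}

Nothing algebraic is asked of $\cZ'$. Nonlinearity modulo the small factor $N$ is enough to force independence. We have not computed $\delta$.

\begin{remark}
Let us compare this with earlier work. The equidistribution of the single family $\Lambda_q(P(a))$ on the modular surface, for $q$ prime, is due to Fouvry, Kowalski and Michel \cite{FKM}. For pairs, the linear case $P(a)=ba$, with $b$ varying, is the unipotent mixing problem of Blomer and Michel \cite{BM}.

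For linear maps and for monomials the set of pairs has a multiplicative symmetry. This makes the joining theorem of Einsiedler and Lindenstrauss \cite{EL} available, without a rate; see \cite{ELS,BM}. A symmetry of the same kind is used in the work of Kim \cite{Ki} on the mixing conjecture for CM points. When $a$ is a real variable, the analogous problem is that of expanding translates of curves, treated by Shah \cite{Sh} and Yang \cite{Ya}. There the limit measures are invariant under a unipotent flow; for effective results on such flows in products see \cite{LMY}.

A polynomial such as $t^3+t$, taken modulo a squarefree $q$, has neither kind of symmetry. As far as we know, \eqref{eq:main} had not been proved for it along any sequence of moduli.
\end{remark}

\begin{remark}
We expect \eqref{eq:main} to hold for all $q\to\infty$, but we do not prove this. Our method needs a factorization of $q$, and the case of prime $q$ remains open.
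\end{remark}

\subsection{Points of small height}
Theorem \ref{thm:curve} has a consequence that can be stated without $X$. Define the height $\hgt(y)$ of $y\in\PP(\Z/q)$ to be the length of the shortest nonzero $v\in\Z^2$ with $v\bmod q\in y$. Every point has height $O(q^{1/2})$. On a curve, we can pass below this square-root bound in both coordinates at once.

\begin{corollary}\label{cor:height}
Given $d$ and $\eta>0$, there is $\delta>0$ as follows. Let $q$ be squarefree with a divisor in $[q^\eta,q^{1/10}]$, and let $\cZ=\prod_{\ell\mid q}\cZ_\ell$ be a nonempty product of $d$-curves. For $q^{1/2-\delta}\leq B\leq\frac12q^{1/2}$,
$$\#\{(y,z)\in\cZ:\ \hgt(y),\hgt(z)\leq B\}=\Bigl(\frac{3B^2}{\pi q}\Bigr)^2|\cZ|\,\bigl(1+O_{d,\eta}(q^{-\delta})\bigr).$$
\end{corollary}

\subsection{Outline of the argument}
Fix the point of $\cZ'$, and sum over the variables modulo $N$. The result has the form $\langle\gamma\varphi,K\gamma'\varphi'\rangle$, where
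\begin{itemize}
\item[-] $K$ is the incidence matrix of the curve modulo $N$;
\item[-] $\varphi,\varphi'$ are functions on $\PP(\Z/N)$, taken from a short list;
\item[-] $\gamma,\gamma'\in\PGL(\Z/N)$ record the level structures of the two lattices of index $q'$.
\end{itemize}
Each of $\gamma,\gamma'$ is well distributed, by the spectral gap for Hecke operators. We know nothing about their joint law $\nu$.

We must therefore bound a matrix coefficient of $A=\int\gamma^{-1}K\gamma'\,d\nu$. A high power of $AA^t$ is an average of words
$$h_0\,K\,h_1\,K^t\,h_2\,K\cdots K^t\,h_r .$$
The main observation is that $h_0,\dots,h_{r-1}$ are jointly well distributed, \emph{whatever $\nu$ is}. Only $h_r$ is out of our control. It has at most $N^3$ values, however long the word. A long random word moves $16$ given points almost independently, and the resulting moment bound pays for these $N^3$ values. The independence is a geometric fact, and it is here that $(d_1,d_2)\neq(1,1)$ is used.

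Several ingredients have precedents. Summing first over a small factor of the modulus is the $q$-analogue of van der Corput's method \cite{HB}. Cauchy--Schwarz is used to pass from a measure to an invariant measure dominating it in \cite{Ve} and \cite{MV}. Long random words are the standard route to a spectral gap, as in \cite{BG}, and high moments appear in \cite{Ki}. The decreasing sequence of finite covers in \S\ref{ss:fibre} is in the spirit of Koll\'ar \cite{Ko}. Tao \cite{Ta} uses the Lang--Weil estimate in a related way to obtain expansion.

\subsection{Plan of the paper}
Section \ref{sec:geom} is pure algebraic geometry. Section \ref{sec:local} turns it into an estimate modulo $N$. Section \ref{sec:global}, which is independent of these two, collects what we need about Hecke points. The theorems are proved in \S\ref{sec:proof}. A reader willing to accept Proposition \ref{prop:geom} may begin with the notation of \S\ref{ss:not} and go on to \S\ref{sec:local}.

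Unless otherwise indicated, implied constants depend only on $d$. So does the constant $C$, which may change from line to line. We write $G=\PGL$.

\section{Chains of correspondences: geometry}\label{sec:geom}

\subsection{Notation}\label{ss:not}
Let $Z\subset\PP\times\PP$ be a geometrically integral curve whose projections $\pi_1,\pi_2$ are nonconstant and not both of degree one. Let $Z^\circ$ be the open set on which $Z$ is smooth and both projections are \'etale. Fix $s\geq1$, and let $V\subset(\PP)^s$ be the variety of tuples of distinct points. The group $G$ acts diagonally on $V$, and the $\pi_j$ are applied to tuples coordinatewise.

Given $y\in V$, define varieties $W_n=W_n(y)$ and endpoint maps $e_n:W_n\to V$ as follows. Put $W_0=G$ and $e_0(g)=gy$. For $n$ even, put
\begin{gather*}
W_{n+1}=\{(w,\zeta,g)\in W_n\times(Z^\circ)^s\times G:\ \pi_1\zeta=e_n(w),\ \pi_2\zeta\in V\},\\
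e_{n+1}(w,\zeta,g)=g\,\pi_2\zeta .
\end{gather*}
For $n$ odd, exchange $\pi_1$ and $\pi_2$. Thus a point of $W_n$ is a chain in which the tuple is carried back and forth by $Z$, with a M\"obius transformation between any two steps. The variety $W_n$ is \'etale over $G^{n+1}$. The group $G$ acts on its last factor, and $e_n$ is equivariant.

For the rest of this section the ground field is $\C$.

\begin{proposition}\label{prop:geom}
Every $W_n$ is irreducible. For all sufficiently large $n$, the map $e_n$ is dominant and its generic fibre is geometrically irreducible.
\end{proposition}

\subsection{A single step}
For $y\in V$ and $j\in\{1,2\}$, let
$$Y_j(y)=\{(g,\zeta)\in G\times(Z^\circ)^s:\ \pi_j\zeta=gy\}.$$

\begin{lemma}\label{lem:step}
$Y_j(y)$ is irreducible, and $\pi_1\zeta,\pi_2\zeta\in V$ on a dense open subset of it.
\end{lemma}

\begin{proof}
The variety $Y_j(y)$ is \'etale over $G$, so it suffices to prove that its monodromy is transitive. Let $\Sigma$ be the monodromy group of $\pi_j$. It is transitive, and it is generated by the conjugates of the local monodromies at the branch points $b\in\PP$.

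The monodromy group $\Sigma'$ of $Y_j(y)\to G$ is a subgroup of $\Sigma^s$. It surjects onto each factor, since $g\mapsto gy_i$ is a fibration with connected fibres. On the irreducible divisor $\{gy_i=b\}$, the point $gy_k$ is nonconstant for each $k\neq i$. A small loop around this divisor therefore acts trivially in the factors $k\neq i$, and by a local monodromy at $b$ in the factor $i$. Hence $\Sigma'=\Sigma^s$.

For the last assertion, note that $(gy_i,gy_k)$ runs over all pairs of distinct points. The pairs which $Z$ can carry to a common point lie on a curve.
\end{proof}

Write $W_n=W_n^-\times G$, where $G$ is the last factor. The map $W_{n+1}^-\to W_n^-$ is smooth, and its fibres are nonempty open subsets of varieties $Y_j(\cdot)$. By induction, $W_n$ is irreducible.

\subsection{Moving one coordinate}
To fix ideas we suppose from now on that $\deg\pi_1\geq2$. In the other case, exchange the two projections and the two parities of $n$.

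\begin{lemma}\label{lem:flip}
Let $E\subset V$ be closed, nonempty and $G$-invariant. Suppose that, for $z$ in a dense subset of $E$ and $(g,\zeta)$ in a dense open subset of $Y_2(z)$,
\begin{equation}\label{eq:flip}
\zeta'\in(Z^\circ)^s,\quad\pi_1\zeta'=\pi_1\zeta,\quad\pi_2\zeta'\in V\quad\Longrightarrow\quad\pi_2\zeta'\in E .
\end{equation}
Then $E=V$.
\end{lemma}

\begin{proof}
Fix such a $z$ and an index $i$. Choose $(g,\zeta)$ in the given open set so that the $\pi_1$-fibre of $\zeta_i$ contains a second point $\zeta_i'\in Z^\circ$. Put $u=\pi_2\zeta_i=gz_i$ and $u'=\pi_2\zeta_i'$. Since $Z$ is embedded in $\PP\times\PP$, we have $u'\neq u$.

Now perturb $g$ subject to $gz_i=u$. The tuple $\zeta$ follows continuously, and $\zeta_i$ stays fixed. The stabilizer of $z_i$ is transitive on the rest of $\PP$, so $g^{-1}u'$ takes infinitely many values. For all but finitely many of them, \eqref{eq:flip} applies to the tuple obtained from $\zeta$ on replacing $\zeta_i$ by $\zeta_i'$. Translating by $g^{-1}$, we find that $z$ remains in $E$ when $z_i$ is replaced by $g^{-1}u'$.

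Thus the closure $\overline E$ in $(\PP)^s$ contains the $i$-th coordinate line through $z$. By density it contains the $i$-th coordinate line through each of its points. This holds for every $i$, so $\overline E=(\PP)^s$.
\end{proof}

\subsection{Dominance}
Let $E_n$ be the closure of the image of $e_n$ in $V$. It is irreducible and $G$-invariant. A step can be retraced, so $E_n\subset E_{n+2}$. Hence $E_n$ is eventually equal to a fixed $E^+$ for $n$ even, and to a fixed $E^-$ for $n$ odd.

Let $\zeta\in(Z^\circ)^s$ have both projections in $V$. Then
$$\pi_1\zeta\in E^+\iff\pi_2\zeta\in E^- .$$
Indeed, each implication holds by definition when the relevant tuple lies in the image of $e_n$, and extends to the closure because \'etale maps are open. So $E^-$ satisfies the hypothesis of Lemma \ref{lem:flip}. We conclude that $E^-=V$, and then that $E^+=V$. Thus $e_n$ is dominant for large $n$.

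\subsection{The generic fibre}\label{ss:fibre}
Put $\cY=\{(g,\zeta)\in G\times(Z^\circ)^s:\pi_2\zeta\in V\}$. It has two smooth maps
$$\alpha(g,\zeta)=\pi_1\zeta\in(\PP)^s,\qquad\beta(g,\zeta)=g\,\pi_2\zeta\in V .$$
The fibres of $\beta$ are irreducible, by Lemma \ref{lem:step}.

\begin{lemma}\label{lem:div}
Let $\cD\subset(\PP)^s$ be a $G$-invariant prime divisor. Then $\beta$ is dominant on some component of $\alpha^{-1}(\cD)$.
\end{lemma}

\begin{proof}
We have $\alpha^{-1}(\cD)=G\times S$, where
$$S=\{\zeta\in(Z^\circ)^s:\ \pi_1\zeta\in\cD,\ \pi_2\zeta\in V\}.$$
We first check that $S$ is nonempty. A general point of $\cD$ has at most one pair of equal coordinates. After a general translation, lifts of distinct coordinates have distinct images under $\pi_2$. For the equal pair, if there is one, we choose two different lifts.

Suppose that the lemma is false. The closure $E$ of $\pi_2(S)$ in $V$ is a divisor. None of its components has a dense $G$-saturation, so each is $G$-invariant. Moreover $S$ is a union of components of $\pi_2^{-1}(E)$.

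Take $\zeta^0\in S$ lying on no other component of $\pi_2^{-1}(E)$, and put $z=\pi_2\zeta^0$. Such $z$ are dense in $E$. If $(g,\zeta)\in Y_2(z)$ is near $(1,\zeta^0)$, then $\zeta\in\pi_2^{-1}(E)$, and so $\zeta\in S$. As $Y_2(z)$ is irreducible, $\zeta\in S$ for all $(g,\zeta)\in Y_2(z)$. Hence \eqref{eq:flip} holds, and Lemma \ref{lem:flip} gives $E=V$. This is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:geom}]
For large $n$, let $L_n$ be the algebraic closure of $\C(V)$ in $\C(W_n)$, and let $c_n=[L_n:\C(V)]$. We must show that $c_n=1$ eventually.

Let $n$ be even. Then $W_{n+1}$ is the fibre product of $e_n$ and $\alpha$, and it is integral. Therefore $L_n\otimes_{\C(V),\alpha}\C(\cY)$ is a field, of degree $c_n$ over $\C(\cY)$. Since $\C(W_n)/L_n$ is a regular extension, this field is the algebraic closure of $\C(\cY)$ in $\C(W_{n+1})$.

The extension $\C(\cY)/\beta^*\C(V)$ is also regular. So $L_{n+1}\otimes_{\C(V),\beta}\C(\cY)$ is a field, of degree $c_{n+1}$ over $\C(\cY)$, and it lies in $\C(W_{n+1})$. Hence
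\begin{equation}\label{eq:fields}
L_{n+1}\otimes_{\C(V),\beta}\C(\cY)\ \subset\ L_n\otimes_{\C(V),\alpha}\C(\cY).
\end{equation}
In particular $c_{n+1}\leq c_n$. The same argument gives this inequality for $n$ odd.

Suppose now that $n$ is even and $c_n>1$. By purity of the branch locus and the simple connectedness of $(\PP)^s$, the field $L_n$ ramifies along some prime divisor $\cD$. The connected group $G$ acts on $L_n$ and permutes the finitely many such divisors, so $\cD$ is invariant. Consider the component of $\alpha^{-1}(\cD)$ given by Lemma \ref{lem:div}. The right side of \eqref{eq:fields} is ramified along it, because $\alpha$ is smooth. The left side is not, because this component dominates $V$ under $\beta$. Thus $c_{n+1}<c_n$.
\end{proof}

\section{Chains of correspondences: estimates modulo $N$}\label{sec:local}

Throughout this section $m=16$.

\subsection{Reduction modulo $\ell$}

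\begin{lemma}\label{lem:LW}
There are $n$ and $\ell_0$, depending only on $d$, with the following property. Let $\ell>\ell_0$, let $Z/\F_\ell$ be as in the definition of a $d$-curve, let $s\leq m$, and let $y\in V(\F_\ell)$. Then
$$\sum_{y'\in V(\F_\ell)}\Bigl|\frac{\#\{w\in W_{2n}(y)(\F_\ell):e_{2n}(w)=y'\}}{|G(\F_\ell)|^{2n+1}}-\frac1{|V(\F_\ell)|}\Bigr|\ll\ell^{-1/2}.$$
\end{lemma}

\begin{proof}
The triples $(s,Z,y)$ are parametrized by a scheme $\mathcal B$ of finite type over $\Z$. Let $\mathcal B_k\subset\mathcal B$ be the set where $W_k$ is geometrically irreducible and $e_k$ is dominant with geometrically irreducible generic fibre. This set is constructible \cite[\S9]{EGA}.

By Proposition \ref{prop:geom} and its proof, the $\mathcal B_k$ increase on $\mathcal B_{\mathbb Q}$ and cover it. The constructible topology is compact, so $\mathcal B_{\mathbb Q}\subset\mathcal B_{2n}$ for some $n$. The complement of $\mathcal B_{2n}$ then lies above finitely many primes.

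For the remaining $\ell$, all but $O(\ell^{s-1})$ of the points $y'$ have a geometrically irreducible fibre of dimension $3(2n+1)-s$. This is uniform in the parameters, again by constructibility. By Lang--Weil \cite{LW}, each such $y'$ receives mass $\ell^{-s}(1+O(\ell^{-1/2}))$, and the total mass is $1+O(\ell^{-1/2})$. The lemma follows.
\end{proof}

\subsection{A tensor power estimate}
Fix $n$ as in Lemma \ref{lem:LW}, and let $\cZ_\ell$ be a $d$-curve. We define three matrices indexed by $\PP(\F_\ell)$:
$$K_\ell(y,z)=1_{\cZ_\ell}(y,z),\qquad J_\ell(y,z)=\frac1{\ell+1},\qquad\Pi_\ell=I-J_\ell .$$
On $\PP(\F_\ell)^m$, let $\Av$ be the matrix which averages over the diagonal action of $G(\F_\ell)$. Put
$$U_\ell=\Av\,\bigl(K_\ell^{\otimes m}\,\Av\,(K_\ell^t)^{\otimes m}\,\Av\bigr)^n .$$
The \emph{mass} of a row, a column or a whole matrix is the sum of the absolute values of its entries. We write $|T|$ for the mass of the matrix $T$. All the matrices just defined have rows and columns of mass $O(1)$.

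\begin{proposition}\label{prop:tensor}
One has $\bigl|(U_\ell\,\Pi_\ell^{\otimes m})^{m^2}\bigr|\ll\ell^{m/2}$.
\end{proposition}

The trivial bound is $O(\ell^m)$.

\begin{proof}
We may assume that $\ell$ is large. We drop the index $\ell$ and put $T=U\Pi^{\otimes m}$.

The \emph{type} of $y\in\PP(\F_\ell)^m$ is the partition of $\{1,\dots,m\}$ according to equality of coordinates. Call $y$ \emph{regular} if some block of its type is a singleton. There are $O(\ell^{m/2})$ irregular tuples.

The entries of $U$ are weighted counts of paths. A path \emph{merges} if two distinct coordinates become equal at some step. Write $U=U_0+U_1+U_2$, where
\begin{itemize}
\item[-] $U_0$ counts the paths of constant type;
\item[-] $U_1$ counts the other paths that do not merge, and these end at a strictly finer type;
\item[-] $U_2$ counts the paths that merge.
\end{itemize}
After each factor $\Av$, a pair of distinct coordinates is uniformly distributed among pairs of distinct points. Only $O(\ell)$ such pairs can be merged by $K$ or $K^t$. Hence the rows of $U_2$ have mass $O(1/\ell)$. Likewise, in each row of $\Pi^{\otimes m}$, the entries that merge two coordinates have mass $O(1/\ell)$.

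Suppose that the type of $y$ has $s$ blocks, and identify the tuples of this type with $V(\F_\ell)$. Since $K$ takes only the values $0$ and $1$, the row of $U_0$ at $y$ is the distribution of Lemma \ref{lem:LW}, up to an error of mass $O(1/\ell)$. The error accounts for paths through the $O(1)$ points of $Z$ which were deleted or lie outside $Z^\circ$. So this row is within $O(\ell^{-1/2})$ of the uniform distribution on tuples of the type of $y$.

If $\{i\}$ is a block, that uniform distribution is within $O(1/\ell)$ of a vector independent of the $i$-th coordinate. Such a vector is killed by $\Pi^{\otimes m}$. Thus the regular rows of $U_0\Pi^{\otimes m}$ have mass $O(\ell^{-1/2})$.

For $1\leq t\leq m$, let $\rho_t$ be the largest mass of a row of $T^t$ at a regular tuple with at least $m+1-t$ blocks. A tuple with $m$ blocks has a zero row in $U_1$, so $\rho_1\ll\ell^{-1/2}$. Up to mass $O(1/\ell)$, the matrix $U_1\Pi^{\otimes m}$ carries a regular tuple to regular tuples with more blocks. Hence $\rho_t\ll\ell^{-1/2}+\rho_{t-1}$. It follows that every regular row of $T^m$ has mass $O(\ell^{-1/2})$.

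Finally write $T^m=T_{\rm reg}+T_{\rm irr}$, separating the regular rows from the others. Then
$$T^{m^2}=T_{\rm reg}^m+\sum_{i=0}^{m-1}T_{\rm reg}^i\,T_{\rm irr}\,T^{m(m-1-i)} .$$
The first term has mass $\ll\ell^m(\ell^{-1/2})^m$. Each of the others has mass $\ll|T_{\rm irr}|\ll\ell^{m/2}$, because the outer factors have rows and columns of bounded mass.
\end{proof}

\subsection{Arbitrary couplings}
Let $N$ be squarefree and let $G_N=G(\Z/N)$. We give $\PP(\Z/N)$ its uniform probability measure, and write $\langle\cdot,\cdot\rangle$ for the resulting inner product on real functions. Points of $\PP$ are lines of row vectors, and $G_N$ acts on functions by $(\gamma\varphi)(y)=\varphi(y\gamma)$. Put
$$K=\bigotimes_{\ell\mid N}K_\ell,\qquad\Pi^{(e)}=\bigotimes_{\ell\mid e}\Pi_\ell\otimes\bigotimes_{\ell\mid N/e}J_\ell\qquad(e\mid N).$$
The $\Pi^{(e)}$ are orthogonal projections. They commute with $G_N$ and sum to the identity.

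\begin{proposition}\label{prop:coupling}
There is $\delta_1\in(0,\frac12)$, depending only on $d$, with the following property. Let $\nu$ be a positive measure on $G_N\times G_N$, both of whose marginals are at most $\Delta$ times the uniform probability measure. Let $\varphi,\varphi'$ be real functions bounded by $1$, and suppose that $\varphi=\Pi^{(e)}\varphi$ for some $e\geq N^{1/2}$. Then
$$\Bigl|\int\langle\gamma\varphi,K\gamma'\varphi'\rangle\,d\nu(\gamma,\gamma')\Bigr|\leq C^{\omega(N)}\Delta\,N^{-\delta_1}.$$
\end{proposition}

\begin{proof}
Put $A=\int\gamma^{-1}K\gamma'\,d\nu$, so that the left side is $x=|\langle\varphi,A\varphi'\rangle|$. Cauchy--Schwarz gives $x^2\leq\langle\varphi,AA^t\varphi\rangle$.

If $S$ is positive semidefinite, then $\langle\varphi,S\varphi\rangle^k\leq\langle\varphi,S^k\varphi\rangle$, because $\langle\varphi,\varphi\rangle\leq1$. We apply this first to $S=AA^t$ with $k=n$, and then to $S=\Pi^{(e)}(AA^t)^n\Pi^{(e)}$ with $k=m^2$. Writing $r=2nm^2$, we obtain
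$$x^r\leq\bigl\langle\varphi,\bigl((AA^t)^n\Pi^{(e)}\bigr)^{m^2}\varphi\bigr\rangle .$$

Expand the right side as an integral over $r$ pairs $(\gamma_i,\gamma_i')$ with respect to $\nu^{\otimes r}$. The integrand is
$$\Theta(h)=\langle\varphi,\ h_0\,K\,h_1\,K^t\,h_2\,K\cdots K^t\,h_r\,\varphi\rangle ,$$
with a factor $\Pi^{(e)}$ understood after each of $h_{2n},h_{4n},\dots,h_r$. Here
$$h_0=\gamma_1^{-1},\quad h_1=\gamma_1'\gamma_2'^{-1},\quad h_2=\gamma_2\gamma_3^{-1},\quad\dots,\quad h_{r-1}=\gamma_{r-1}'\gamma_r'^{-1},\quad h_r=\gamma_r .$$
Let $i<r$. Once the first $i$ pairs are given, prescribing $h_i$ prescribes one coordinate of the next pair. The set of pairs with that coordinate has measure at most $\Delta/|G_N|$. So the image of $\nu^{\otimes r}$ under $(h_0,\dots,h_{r-1})$ is at most $\Delta^r$ times the uniform probability measure.

Write $\mathbb E$ for uniform averages. Since $m$ is even, H\"older's inequality gives
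$$x^r\leq\Delta^r\,\mathbb E_{h_0,\dots,h_{r-1}}\max_{h_r}|\Theta(h)|\leq\Delta^r\bigl(|G_N|\ \mathbb E_{h_0,\dots,h_r}\Theta(h)^m\bigr)^{1/m}.$$
On passing to $m$-th tensor powers, each average over $h_i$ becomes a factor $\Av$ at every prime. Hence $\mathbb E\,\Theta^m=\langle\varphi^{\otimes m},\mathcal T\varphi^{\otimes m}\rangle$, where
$$\mathcal T=\bigotimes_{\ell\mid e}(U_\ell\Pi_\ell^{\otimes m})^{m^2}\otimes\bigotimes_{\ell\mid N/e}(U_\ell J_\ell^{\otimes m})^{m^2}.$$
Mass is multiplicative in tensor products. We use Proposition \ref{prop:tensor} for $\ell\mid e$ and the trivial bound for $\ell\mid N/e$, and find
$$\mathbb E\,\Theta^m\leq N^{-m}|\mathcal T|\leq C^{\omega(N)}e^{-m/2}\leq C^{\omega(N)}N^{-4}.$$
Since $|G_N|\leq N^3$, the proposition holds with $\delta_1=1/(mr)$.
\end{proof}

\section{Hecke points with level structure}\label{sec:global}

In this section $q=Nq'$ is as in Theorem \ref{thm:curve}, so that $q'\geq N^9$.

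\subsection{The spectral gap}
Let $(k,N)=1$. Consider the primitive integer matrices $M$ of determinant $k$ which are congruent to $\mathrm{diag}(1,k)$ modulo $N$. Their classes modulo $\Gamma(N)$ on the left correspond to the points of $\PP(\Z/k)$. For a function $f$ on $\Gamma(N)\backslash\SL(\R)$, let $T_kf(g)$ be the average of $f(k^{-1/2}Mg)$ over these classes.

We use one fact from the theory of automorphic forms: uniformly in $N$,
\begin{equation}\label{eq:gap}
\|T_kf\|_2\ll k^{-1/3}\|f\|_2\qquad\text{if $f$ has mean zero.}
\end{equation}
This follows from the exponent $7/64$ towards the Ramanujan conjecture \cite{KS}; see \cite{COU} for the passage to operator norms. The operator $T_k$ commutes with right translations, so it does not increase Lipschitz constants.

For $H\geq1$, let $\Omega_H\subset\SL(\R)$ be the set of elements of operator norm at most $H$. Its volume is $O(H^2)$.

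\subsection{The lattices of index $q'$}
Call $y'\in\PP(\Z/q')$ \emph{good} if every nonzero vector of $\Lambda_{q'}(y')$ has length at least $2/H$. For each good $y'$, a reduced basis provides an integer matrix $M(y')$ of determinant $q'$ such that
$$\Lambda_{q'}(y')=\Z^2g(y'),\qquad g(y'):=q'^{-1/2}M(y')\in\Omega_H .$$
We fix one such matrix.

\begin{lemma}\label{lem:cusp}
The proportion of $y'$ which are not good is $O(2^{\omega(q)}H^{-2})$.
\end{lemma}

\begin{proof}
Write a shortest nonzero vector of $q'^{1/2}\Lambda_{q'}(y')$ as $kv$, with $v$ primitive in $\Z^2$ and $k\geq1$. Then $k\mid q'$, and $v$ determines $y'$ modulo $q'/k$. A given pair $(k,v)$ therefore accounts for a proportion at most $k/q'$. If $y'$ is not good, there are $O(q'/(Hk)^2)$ choices of $v$. It remains to note that $\sum_{k\mid q'}1/k\leq2^{\omega(q)}$.
\end{proof}

\begin{lemma}\label{lem:level}
For $\gamma\in G_N$, the proportion of $y'$ which are good and for which $M(y')$ has image $\gamma$ in $G_N$ is $O(2^{\omega(N)}H^2/|G_N|)$.
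\end{lemma}

\begin{proof}
At most $2^{\omega(N)}$ matrices $M_0$ modulo $N$ of determinant $q'$ have image $\gamma$. Fix one, and choose $\sigma\in\SL(\Z)$ with $\sigma M_0\equiv\mathrm{diag}(1,q')$.

Let $\chi$ be the characteristic function of the image of $\sigma\Omega_{2H}$ in $\Gamma(N)\backslash\SL(\R)$. Let $\mathcal O\subset\Omega_2$ be a fixed small neighbourhood of the identity. For every $u\in\mathcal O$, the proportion of good $y'$ with $M(y')\equiv M_0$ is at most $T_{q'}\chi(u)$.

Note that $|\SL(\Z/N)|=|G_N|$. For the invariant probability measure, $\chi$ therefore has mean $O(H^2/|G_N|)$, and $\mathcal O$ has measure $\gg1/|G_N|$. We average over $u\in\mathcal O$ and apply \eqref{eq:gap} and Cauchy--Schwarz. The proportion is then $\ll H^2/|G_N|+Hq'^{-1/3}$. This suffices, because $q'^{1/3}\geq N^3\geq|G_N|$.
\end{proof}

\subsection{The fibres modulo $N$}
For $f$ on $X$ and $g\in\SL(\R)$, define a function on $\PP(\Z/N)$ by
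$$\varphi_{f,g}(y)=f(\Lambda_N(y)g).$$
If $y'$ is good and $y\in\PP(\Z/N)$, then $\Lambda_q(y,y')=\Lambda_N(yM(y')^{-1})\,g(y')$. Hence
\begin{equation}\label{eq:fibre}
f(\Lambda_q(y,y'))=\bigl(M(y')^{-1}\varphi_{f,g(y')}\bigr)(y).
\end{equation}

\begin{lemma}\label{lem:old}
Suppose that $\|f\|\leq1$ and $\mu(f)=0$. For $g\in\Omega_H$, and $e\mid N$ with $e\leq N^{1/2}$,
$$\|\Pi^{(e)}\varphi_{f,g}\|_{L^1}\ll2^{\omega(N)}\bigl(H^{-2}+H^3N^{-1/6}\bigr).$$
\end{lemma}

\begin{proof}
Expanding each $\Pi_\ell=I-J_\ell$, we write $\Pi^{(e)}\varphi_{f,g}$ as a signed sum, over $k\mid e$, of the functions $y\mapsto(T_{N/k}f)(\Lambda_k(y)g)$. Here the Hecke operators are those of level one. The $L^1$-norm of such a function is $F(g)$, where $F=T_k|T_{N/k}f|$.

The function $F$ is $1$-Lipschitz, and $\|F\|_2\ll N^{-1/6}$ by \eqref{eq:gap}. A ball of radius $\rho\asymp H^{-2}$ about $g$ injects into $X$. Averaging over this ball gives $F(g)\ll\rho+\rho^{-3/2}N^{-1/6}$.
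\end{proof}

\section{Proof of the theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:curve}}
The hypotheses are symmetric in the two coordinates. After subtracting means and rescaling, we may therefore assume that $\mu(f_1)=0$ and $\|f_1\|,\|f_2\|\leq1$. Since $|\PP(\Z/q)|\leq2^{\omega(q)}q$, it is enough to prove that
$$\mathcal S:=\frac1{|\PP(\Z/q)|}\sum_{(y,z)\in\cZ}f_1(\Lambda_q(y))f_2(\Lambda_q(z))\ll C^{\omega(q)}DN^{-\delta}.$$
We shall use the trivial bound
\begin{equation}\label{eq:triv}
|\langle\varphi,K\varphi'\rangle|\leq d^{\omega(N)}\|\varphi\|_{L^1}\|\varphi'\|_{L^\infty},
\end{equation}
together with $|\cZ'|\leq D\,|\PP(\Z/q')|$.

Put $H=N^{\delta_1/13}$. By Lemma \ref{lem:cusp}, the pairs $(y',z')\in\cZ'$ in which $y'$ or $z'$ is not good contribute $O(C^{\omega(q)}DH^{-2})$ to $\mathcal S$. We discard them.

Partition $\Omega_H$ into $O(H^5)$ cells of diameter at most $1/H$, and choose a point $g_a$ in the cell $a$. In \eqref{eq:fibre}, replace $g(y')$ and $g(z')$ by the chosen points of their cells. This changes the values of $f_1$ and $f_2$ by at most $1/H$, so that
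$$\mathcal S=\sum_{a,b}\int\langle\gamma\varphi_{f_1,g_a},K\gamma'\varphi_{f_2,g_b}\rangle\,d\nu_{a,b}(\gamma,\gamma')+O(C^{\omega(q)}DH^{-1}).$$
The measure $\nu_{a,b}$ is defined as follows. For each remaining pair $(y',z')$ with $g(y')$ in the cell $a$ and $g(z')$ in the cell $b$, it places mass $|\PP(\Z/q')|^{-1}$ at $(M(y')^{-1},M(z')^{-1})$. These measures have total mass at most $D$. By Lemma \ref{lem:level}, each satisfies the hypothesis of Proposition \ref{prop:coupling} with $\Delta\ll2^{\omega(N)}DH^2$.

Now decompose $\varphi_{f_1,g_a}=\sum_{e\mid N}\Pi^{(e)}\varphi_{f_1,g_a}$.
\begin{itemize}
\item[-] By Lemma \ref{lem:old} and \eqref{eq:triv}, the terms with $e\leq N^{1/2}$ contribute
$$\ll C^{\omega(N)}D\,(H^{-2}+H^3N^{-1/6}).$$
\item[-] For $e>N^{1/2}$, the function $\Pi^{(e)}\varphi_{f_1,g_a}$ is bounded by $2^{\omega(N)}$. We apply Proposition \ref{prop:coupling} to each of the $O(H^{10})$ pairs $(a,b)$. These terms contribute
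$$\ll C^{\omega(N)}D\,H^{12}N^{-\delta_1}.$$
\end{itemize}
Both contributions are $O(C^{\omega(q)}DH^{-1})$. This proves the theorem with $\delta=\delta_1/13$. \qed

\subsection{Proof of Theorem \ref{thm:poly}}
Let $d=\deg P$, and let $c$ be the leading coefficient of $P$. Put
$$\cZ=\{([a:1],[P(a):1]):\ a\bmod q\}.$$
This set has $q$ elements and factors by the Chinese remainder theorem. If $\ell\,\|\,q$ and $\ell\nmid c$, its factor at $\ell$ is the graph of a morphism of degree $d$ with one point deleted, and so is a $d$-curve.

Let $q_\flat$ be the powerful part of $q$. For any admissible $N$ prime to $c$, we may take $D=|c|\,d^{\omega(q)}q_\flat$ in Theorem \ref{thm:curve}. The two sides of \eqref{eq:main} then differ by
\begin{equation}\label{eq:final}
O_P\bigl(C^{\omega(q)}q_\flat N^{-\delta}\|f_1\|\|f_2\|\bigr).
\end{equation}

Suppose that $q$ is squarefree and has a divisor $N_0\leq q^{1/10}$. We take $N=N_0/(N_0,c)$. If $N_0\geq q^\eta$, this gives the power saving, because $C^{\omega(q)}=q^{o(1)}$. For (1), let $N_0$ be the product of the $k=\lfloor\omega(q)/10\rfloor$ smallest prime factors of $q$. Then $k!\leq N_0\leq q^{1/10}$, and \eqref{eq:final} tends to zero.

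For (2), recall that almost all $q$ satisfy $\omega(q)\leq2\log\log q$ and $q_\flat\leq\log q$. By the sieve, almost all $q$ also have a prime factor in $[\exp(\sqrt{\log q}),q^{1/10}]$. For large $q$ this prime divides $q$ exactly once and does not divide $c$. We take it as $N$. \qed

\subsection{Proof of Corollary \ref{cor:height}}
Since $\cZ$ is nonempty, Weil's bound gives $|\cZ|\geq C^{-\omega(q)}q$. We may take $D=d^{\omega(q)}$. The error in Theorem \ref{thm:curve} is then $O_{d,\eta}(|\cZ|q^{-\delta_0}\|f_1\|\|f_2\|)$ for some $\delta_0=\delta_0(d,\eta)>0$.

Let $\lambda(x)$ be the length of a shortest nonzero vector of $x\in X$. The function $\log\lambda$ is Lipschitz, and $\mu\{\lambda\leq\epsilon\}=3\epsilon^2/\pi$ for $\epsilon\leq1$. Put $\epsilon=Bq^{-1/2}$. For $0<\kappa\leq\frac12$, the characteristic function of $\{\lambda\leq\epsilon\}$ lies between two nonnegative functions $f^\pm$ with
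$$\|f^\pm\|\ll\kappa^{-1},\qquad\mu(f^\pm)=\frac{3\epsilon^2}{\pi}\bigl(1+O(\kappa)\bigr).$$
Taking $f_1=f_2=f^\pm$, we obtain the stated main term with relative error $O(\kappa+\kappa^{-2}\epsilon^{-4}q^{-\delta_0})$. We conclude by choosing $\delta=\delta_0/7$ and $\kappa=\frac12q^{-\delta}$. \qed

\end{document}
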